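\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{tikz}

\newcommand\RR{\mathbf{R}}
\newcommand\ZZ{\mathbf{Z}}
\newcommand\CC{\mathbf{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cV{\mathcal{V}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title[Homotopy classes of complementary foliations]{Homotopy classes of complementary foliations and para-complex structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A splitting of the tangent bundle of a closed manifold into two plane fields is homotopic to a pair of complementary foliations as soon as each plane field, taken alone, is homotopic to a foliation. This answers a question in Kotschick's update of Hirzebruch's problem list.

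It follows that every almost para-complex structure on a closed four-manifold is homotopic to an integrable one, and that $S^n$ has complementary foliations of dimensions $k$ and $n-k$ whenever it has a $k$-plane field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $M$ be a closed manifold. A \emph{splitting} on $M$ is a pair $(\xi^1,\xi^2)$ of smooth plane fields of positive ranks such that $TM=\xi^1\oplus\xi^2$. It is \emph{integrable} if both plane fields are tangent to foliations. The two foliations are then said to be \emph{complementary}, and they give $M$ a local product structure. Two splittings are \emph{homotopic} if a path of splittings joins them.

For a single plane field, integrability up to homotopy is understood through the work of Thurston \cite{Th1,Th3}. Let us say that a vector bundle of rank $q$ is \emph{of Haefliger type} if it is isomorphic to the normal bundle of a Haefliger structure, that is, if its classifying map lifts to $B\Gamma_q$. Thurston proved that a plane field $\xi$ is homotopic to a foliation exactly when $TM/\xi$ is of Haefliger type. By Bott's vanishing theorem \cite{Bo}, this condition can fail. We prove that asking for two complementary foliations at once creates no further obstruction.

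\begin{thm}
\label{thm:main}
For a splitting $(\xi^1,\xi^2)$ on a closed manifold, the following are equivalent.
\begin{enumerate}
\item The splitting is homotopic to an integrable one.
\item Each of $\xi^1$ and $\xi^2$ is homotopic to a foliation.
\item The bundles $\xi^1$ and $\xi^2$ are of Haefliger type.
\end{enumerate}
\end{thm}

Problem 9 of Hirzebruch's 1954 list \cite{Hi}, attributed to Calabi, asks for a criterion for the existence of an integrable $H$-structure, where $H$ is a closed subgroup of $GL(n,\RR)$. In his update of the list, Kotschick \cite[Section 3]{Ko} singles out the group $H=GL(p,\RR)\times GL(q,\RR)$ as an unsolved case. He raises the question whether (2) implies (1), and observes that it is open already for $p=q=2$. Theorem \ref{thm:main} answers this question. It also gives the criterion: a closed manifold has an integrable $H$-structure if and only if the classifying map of its tangent bundle lifts to $B\Gamma_p\times B\Gamma_q$.

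On open manifolds this criterion is part of the theory of Gromov, Phillips and Haefliger; see \cite{Hae1,Hae2}. If one of the plane fields is a line field, Theorem \ref{thm:main} is Thurston's theorem \cite{Th3}. In dimension three, Hardorp \cite{Har} constructed three mutually transverse foliations on every closed oriented manifold, and Asaoka, Dufraine and Noda \cite{ADN} did so in every homotopy class.

When both ranks are at least two, the closest earlier result is due to Meigniez \cite{Me}. If the tangent bundle of a foliation $\cF$ is of Haefliger type, he finds a foliation which is \emph{quasi-complementary} to $\cF$. This means that the two are transverse except along a set of tangencies of a prescribed form. The tangencies cannot be avoided as long as $\cF$ is fixed. For example, no foliation is complementary to the fibers of the non-trivial $S^2$-bundle over $S^2$. We remove them by deforming both foliations, and obtain the following more precise statement. Here and below, concordance means concordance of Haefliger structures.

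\begin{thm}
\label{thm:deform}
Let $\cF$ be a foliation of dimension $q\geq 2$ and codimension $p\geq 2$ on a closed manifold, and let $\gamma$ be a Haefliger structure whose normal bundle is isomorphic to $T\cF$. Then there are complementary foliations $\cF'$ and $\cG'$ such that
\begin{itemize}
\item $\cF'$ is joined to $\cF$ by a smooth path of foliations, and
\item $\cF'$ is concordant to $\cF$, and $\cG'$ is concordant to $\gamma$.
\end{itemize}
\end{thm}

\medskip

A splitting whose two ranks are equal is also called an \emph{almost para-complex structure}, and a \emph{para-complex structure} if it is integrable. Many almost complex four-manifolds have no complex structure. The para-complex case turns out to be different.

\begin{cor}
\label{cor:four}
Every splitting on a closed four-manifold, in particular every almost para-complex structure, is homotopic to an integrable one. The same holds for every splitting on a closed five-manifold into orientable plane fields.
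\end{cor}

\begin{cor}
\label{cor:simply}
A closed simply connected four-manifold has a pair of complementary two-dimensional foliations if and only if $b_2^+$ and $b_2^-$ are both odd.
\end{cor}

This applies to the K3 surface, and to the non-trivial $S^2$-bundle over $S^2$, which is the example discussed in \cite{Ko}. We can also say in which dimensions complementary foliations exist on spheres.

\begin{cor}
\label{cor:sphere}
Let $0<k<n$. The sphere $S^n$ has complementary foliations of dimensions $k$ and $n-k$ if and only if it has a $k$-plane field.
\end{cor}

\subsection{Outline of Proofs}

The idea comes from the construction of total foliations in \cite[Subsections 2.2 and 3.2]{ADN}, which builds on \cite{Har}. There, a Reeb component of one foliation is made transverse to the others by placing it where their holonomy pushes across its boundary. An unwanted holonomy is then written as a product of two conjugates of rotations, using Herman's theorem, and each factor is absorbed by such a Reeb component.

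We apply this to the tangencies left by Meigniez's theorem. They lie on the boundaries of Reeb components of the second foliation $\cG$, and they disappear if $\cF$ is given a small expanding holonomy. This holonomy has to be cut off. Doing so creates Reeb components in $\cF$, which need holonomy from $\cG$, which creates more Reeb components in $\cG$, and so on. The new point is that the process can be closed up. We arrange four families of Reeb components in a cycle, so that each family absorbs the holonomy needed by the preceding one. All these holonomies are switched on together by one small parameter, and transversality is decided by a first derivative.

Section \ref{chap:turb} prepares the pieces. In Subsection \ref{sec:twist}, we write an expanding vector field locally as a sum of two fields which rotate the circles of an annulus. This elementary lemma takes the place of Herman's theorem. In Subsection \ref{sec:slit}, we absorb such fields in Reeb components. The formula used there is a variant of the one with which Thurston fills holes in \cite[Section 4]{Th1}.

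Section \ref{chap:plug} contains the main construction. The cycle is built in Subsections \ref{sec:config} and \ref{sec:trans}, and the result is a four-dimensional plug. In Subsection \ref{sec:insert}, we show that this one plug removes the tangencies in all dimensions. The two theorems are deduced in Subsection \ref{sec:proof}, and the corollaries in Section \ref{chap:para}.

\section{Turbulization in a product of surfaces}
\label{chap:turb}

\subsection{First variation of a foliation}
\label{sec:variation}

Manifolds, maps and foliations are of class $C^\infty$, and $S^1=\RR/\ZZ$. No orientability is assumed in Theorems \ref{thm:main} and \ref{thm:deform}. A family of foliations is \emph{smooth} if its tangent plane field depends smoothly on the parameter.

Recall that a foliation defines a Haefliger structure, and that a Haefliger structure can be pulled back by any smooth map. A \emph{concordance} between two Haefliger structures on $M$ is a Haefliger structure on $M\times[0,1]$ which restricts to them at the two ends. It is \emph{supported} in a closed set $K$ if it is the constant concordance over $M\setminus K$. Our concordances will all come from pulling back a foliation by a homotopy of maps.

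In this section, $A$ and $B$ are surfaces without boundary, with area forms $\Omega_A$ and $\Omega_B$. A function, form or vector field on a factor is denoted by the same letter as its natural lift to $A\times B$. Let $\cH$ be the \emph{horizontal} foliation $\{A\times b\}_{b\in B}$, and $\cV$ the \emph{vertical} foliation $\{a\times B\}_{a\in A}$.

A two-plane at $(a,b)$ which is transverse to $\cV$ is the graph of a linear map $T_aA\to T_bB$, called its \emph{slope}. Let $(\cG_\eps)$ be a smooth family of foliations with $\cG_0=\cH$ on an open set. On this set, we define the \emph{variation} $\dot\cG$ as the derivative of the slope of $T\cG_\eps$ at $\eps=0$. Exchanging the factors, we define in the same way the variation $\dot\cF:T_bB\to T_aA$ of a family $(\cF_\eps)$ on an open set where $\cF_0=\cV$.

\begin{lemma}
\label{lemma:gauge}
Let $u_i$ be finitely many functions on $A$, let $T_i$ be compactly supported vector fields on $B$, and let $\Psi_\eps$ be the flow of $\sum_i u_iT_i$. On an open set where $\cG_0=\cH$, the variation of $(\Psi_\eps(\cG_\eps))$ is $\dot\cG+\sum_i du_i\otimes T_i$.
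\end{lemma}

\begin{proof}
The vector field is vertical and has compact support in each vertical leaf, so it is complete. In product coordinates, $\Psi_\eps(a,b)=(a,b+\eps\sum_i u_i(a)T_i(b)+O(\eps^2))$. Its differential sends $(v,\eps\dot\cG(v)+O(\eps^2))$ to
\[
\Bigl(v,\ \eps\dot\cG(v)+\eps\sum_i du_i(v)T_i+O(\eps^2)\Bigr).
\]
The base point moves by $O(\eps)$, and this changes the slope only by $O(\eps^2)$.
\end{proof}

\begin{lemma}
\label{lemma:positive}
Let $\Delta(z,\eps)$ be a smooth function, with $z$ ranging over a compact set $K$. Suppose that $\Delta(z,0)\geq 0$ on $K$, and that $\del_\eps\Delta(z,0)>0$ whenever $\Delta(z,0)=0$. Then $\Delta(\cdot,\eps)>0$ on $K$ for all sufficiently small $\eps>0$.
\end{lemma}

\begin{proof}
The zero set of $\Delta(\cdot,0)$ has an open neighborhood $W$ in $K$ on which $\del_\eps\Delta>0$ for all small $\eps$. There, $\Delta(z,\eps)>\Delta(z,0)\geq 0$ for small $\eps>0$. On the compact set $K\setminus W$, the function $\Delta(\cdot,0)$ has a positive lower bound.
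\end{proof}

\subsection{Twists of an annulus}
\label{sec:twist}

\begin{dfn}
A \emph{twist} of a compact annulus $U\subset B$ is a triple $(\theta,s,f)$, where $(\theta,s):U\to S^1\times[-1,1]$ is a diffeomorphism and $f$ is a function on $[-1,1]$ supported in $[-1/2,1/2]$. Its \emph{twist field} is $T=f(s)\del_\theta$, extended to $B$ by zero.
\end{dfn}

We call a zero of a vector field \emph{radial} if the linear part at this zero is the identity. The notion does not depend on coordinates.

\begin{lemma}
\label{lemma:twist}
Let $(\phi,s):U\to S^1\times[-1,1]$ be a diffeomorphism, and let $P$ be a finite subset of the circle $\{s=0\}$. There are twists $(\theta_j,s_j,f_j)$ of $U$, for $j=1,2$, such that $d\phi(\del_{\theta_j})>0$ on $U$ and the sum $T_1+T_2$ of their twist fields has a radial zero at each point of $P$.
\end{lemma}

\begin{proof}
Near $e\in P$, use the coordinates $(x,s)$ with $x=\phi-\phi(e)$. The map
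\[
(x,s)\mapsto\bigl(\log(1+x),\ s/(1+x)\bigr)
\]
is the sum of the identity and a remainder which vanishes at $e$ together with its first derivatives. Multiply this remainder by a rescaled cut-off function which equals $1$ near $e$ and is supported in a disk of radius $\delta$. The $C^1$-norm of the product is $O(\delta)$. Doing this at each point of $P$ with $\delta$ small, we obtain a diffeomorphism $(\theta_1,s_1):U\to S^1\times[-1,1]$ which is $C^1$-close to $(\phi,s)$. In particular, $d\phi(\del_{\theta_1})>0$. Near $e$ we have
\[
\del_{\theta_1}=(1+x)\del_x+s\,\del_s,
\]
because the right-hand side sends $\log(1+x)$ to $1$ and $s/(1+x)$ to $0$.

Put $(\theta_2,s_2)=(\phi,s)$. Take $f_1$ equal to $1$ near $0$, and put $f_2=-f_1$. Then $T_1+T_2=x\,\del_x+s\,\del_s$ near $e$.
\end{proof}

\subsection{Turbulization along slits}
\label{sec:slit}

We now deform $\cH$ so that its holonomy across a given arc in $A$ is the flow of a given twist field. Reeb components will appear at the ends of the arc.

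\begin{dfn}
A \emph{slit} is a subset $c$ of $A$, together with an open neighborhood $N_c$ and a diffeomorphism $(x_1,x_2):N_c\to\RR^2$, of one of the following two kinds.
\begin{itemize}
\item An \emph{arc}: $c=\{|x_1|\leq 1,\ x_2=0\}$. We put $\pi_c=(x_1^2-1,x_2)$.
\item A \emph{ray}: $c=\{x_1\leq 0,\ x_2=0\}$, and the set $\{x_1\leq 1,\ |x_2|\leq 1\}$ is closed in $A$. We put $\pi_c=(x_1,x_2)$.
\end{itemize}
In both cases we put $\rho_c=|\pi_c|$. The zeros of $\rho_c$ are the endpoints of $c$.
\end{dfn}

Fix $0<\delta<1/7$. The set $\{\rho_c\leq 7\delta\}$ consists of one disk $D_e$ around each endpoint $e$ of $c$, and $\pi_c$ is a coordinate system on $D_e$. These disks shrink to the endpoints as $\delta\to0$. Choose functions $m$ and $g$ with values in $[0,1]$ such that
\begin{itemize}
\item $\supp m\subset\left]\delta,7\delta\right[$ and $m=1$ on $[2\delta,6\delta]$,
\item $\supp g\subset\left]-1,1\right[$ and $g=1$ on $[-1/2,1/2]$.
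\end{itemize}
On $\RR^2$ with coordinates $(w_1,w_2)$, put $\eta=\chi_1(w_1)\chi_2(w_2)\,dw_2$. Here $\chi_1=1$ for $w_1\leq-4\delta$ and $\chi_1=0$ for $w_1\geq-3\delta$, while $\chi_2$ is supported in $[-\delta,\delta]$ and has integral $1$. Let
\[
\eta_c=\pm\pi_c^*\eta,
\]
extended to $A$ by zero. The sign may be chosen freely for each slit. We have
\begin{equation}
\label{eqn:eta}
\supp d\eta_c\subset\{3\delta\leq\rho_c\leq5\delta\},
\qquad
\int_{D_e}d\eta_c=\pm1 .
\end{equation}

Suppose that we are given finitely many slits $c$ with pairwise disjoint neighborhoods $N_c$ and, for each of them,
\begin{itemize}
\item a twist $(\theta_c,s_c,f_c)$ of an annulus $U_c\subset B$, with twist field $T_c$, and
\item a function $u_c$ on $A$.
\end{itemize}
We say that $c$ \emph{carries} $T_c$. The annuli may meet one another, and the support of $u_c$ is arbitrary. Write $\Omega_B=J_c\,d\theta_c\wedge ds_c$ on $U_c$. Define a smooth function $\kappa$ on $A\times B$ by
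\[
\kappa=m(\rho_c)\,g(s_c)\quad\text{on }N_c\times U_c,
\]
and $\kappa=0$ elsewhere. Its support lies in the union of the sets $D_e\times U_c$, where $e$ is an endpoint of $c$. Let $E\subset A$ be the union of the disks $D_e$ and of the supports of all the $\eta_c$ and $u_c$, and let $U=\bigcup_cU_c$.

Our families will be indexed by the set
\[
\Pi=([0,1]\times\{0\})\cup(\{1\}\times\RR),
\]
and will be smooth on each of its two parts. For $(t,\eps)\in\Pi$, the parameter $t$ creates the Reeb components and the parameter $\eps$ creates the holonomy.

\begin{prop}
\label{prop:slit}
There is a family $(\Omega_{t,\eps})_{(t,\eps)\in\Pi}$ of two-forms on $A\times B$ whose kernels are tangent to two-dimensional foliations $\cG_{t,\eps}$, with the following properties.
\begin{enumerate}
\item[(a)] $\cG_{0,0}=\cH$, and $\cG_{t,\eps}=\cH$ outside $E\times U$. Outside $\supp\kappa$, we have $\Omega_{t,0}=\Omega_B$.
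\item[(b)] On each vertical leaf, $\Omega_{t,\eps}$ restricts to a non-negative multiple of $\Omega_B$, and $\Omega_{1,0}$ restricts to $(1-\kappa)\Omega_B$.
\item[(c)] $\Omega_{1,0}=J_c\,d\rho_c\wedge ds_c$ at each point of $N_c\times U_c$ where $\kappa=1$.
\item[(d)] Outside $\supp\kappa$, the variation of $(\cG_{1,\eps})$ is $\sum_c(\eta_c+du_c)\otimes T_c$.
\item[(e)] If all the slits are arcs and all the $u_c$ have compact support, then $\cG_{t,\eps}$ is concordant to $\cH$, with support in $K\times U$ for a fixed compact set $K\subset A$.
\end{enumerate}
\end{prop}

\begin{proof}
On $N_c\times U_c$, put
\begin{equation}
\label{eqn:omega}
\omega_c=(1-t\kappa)\bigl(d\theta_c-\eps f_c(s_c)\eta_c\bigr)+t\kappa\,d\rho_c .
\end{equation}
This form equals $d\theta_c$ outside a subset of $N_c\times\Int U_c$ which is closed in $A\times B$. So we obtain a smooth form $\Omega^\circ_{t,\eps}$ on $A\times B$ by taking $J_c\,\omega_c\wedge ds_c$ on each $N_c\times U_c$, and $\Omega_B$ elsewhere.

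We check that $\omega_c$ is non-singular and integrable on each level set of $s_c$. We have $\omega_c(\del_{\theta_c})=1-t\kappa$, and $\omega_c=d\rho_c\neq0$ where $t\kappa=1$. Thus it is non-singular. If $\eps f_c(s_c)\,d\eta_c$ vanishes near a given point of the level set, then locally $d\theta_c-\eps f_c(s_c)\eta_c=dv$ for some function $v$. In this case $\omega_c$ is expressed in terms of the two functions $v$ and $\rho_c$ only, and it equals $dv$ where $\rho_c<\delta$. Hence $\omega_c\wedge d\omega_c=0$. In the remaining case, $\eps\neq0$, $f_c(s_c)\neq0$, and the point lies over $\supp d\eta_c$. Then $t=1$, $g(s_c)=1$, and $m(\rho_c)=1$ nearby by (\ref{eqn:eta}). So $\omega_c=d\rho_c$ near the point.

Therefore $\Omega^\circ_{t,\eps}$ defines a foliation $\cG^\circ_{t,\eps}$. By (\ref{eqn:omega}), its slope outside $\supp\kappa$ is
\begin{equation}
\label{eqn:slope}
\eps\sum_c\eta_c\otimes T_c .
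\end{equation}
Let $\Psi_\eps$ be the flow of $\sum_cu_cT_c$, and put
\begin{equation}
\label{eqn:gauge}
\Omega_{t,\eps}=(\Psi_\eps)_*\Omega^\circ_{t,\eps},
\qquad
\cG_{t,\eps}=\Psi_\eps(\cG^\circ_{t,\eps}).
\end{equation}
The flow is the identity outside $E\times U$, and it preserves each vertical leaf together with its orientation. The form $\Omega^\circ_{t,\eps}$ restricts to $(1-t\kappa)\Omega_B$ on the vertical leaves. These facts and (\ref{eqn:omega}) give (a), (b) and (c). Property (d) follows from (\ref{eqn:slope}) and Lemma \ref{lemma:gauge}.

For (e), the flow gives a concordance between $\cG_{t,\eps}$ and $\cG^\circ_{t,\eps}$ supported in the compact set $E\times U$. Next, let $c$ be an arc. Formula (\ref{eqn:omega}), with $|w|$ and $\pm\eta$ in place of $\rho_c$ and $\eta_c$, defines a foliation on $\RR^2\times B$. It is horizontal outside $Y\times U_c$, where $Y=\{w_1\leq7\delta,\ |w_2|\leq7\delta\}$. Pull it back to $N_c\times B$ by the homotopy
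\[
(x_1,x_2,b)\mapsto(x_1^2-1+2\tau,\ x_2,\ b),\qquad\tau\in[0,1].
\]
For $\tau=0$ we get $\cG^\circ_{t,\eps}$. The preimage of $Y\times U_c$ always lies in $\{x_1^2\leq2,\ |x_2|\leq1\}\times U_c$, and it is empty for $\tau=1$. Outside this preimage, the pull-back is defined by the projection to $B$. Doing this for all the arcs gives the required concordance to $\cH$.
\end{proof}

\section{Construction of complementary foliations}
\label{chap:plug}

\subsection{The plug}
\label{sec:config}

Let $D^2$ be the closed unit disk, with polar coordinates $(\rho,\psi)$. We write $(\vartheta,y)$ for the coordinates on $S^1\times\RR$. The terms horizontal and vertical in the next proposition refer to the product of $\Int D^2$ and $S^1\times\RR$.

\begin{prop}
\label{prop:plug}
There are families $(\cF_{t,\eps})$ and $(\cG_{t,\eps})$ of two-dimensional foliations on $\Int D^2\times S^1\times\RR$, indexed by $\Pi$, and a compact set $K\subset\Int D^2$, with the following properties.
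\begin{enumerate}
\item $\cF_{0,0}=\cV$, and $\cF_{t,\eps}=\cV$ outside $K\times S^1\times\left]-\infty,1\right]$.
\item $\cG_{0,0}=\cH$, and $\cG_{t,\eps}=\cH$ outside $K\times S^1\times[-1,1]$. Moreover, $\cG_{t,\eps}$ is concordant to $\cH$ with support in this set.
\item On $\{y\leq-1\}$, the plane field $T\cF_{t,\eps}$ is spanned by $\del_y$ and $\del_\vartheta+X_\eps$, where $X_\eps$ is a horizontal vector field independent of $y$ and $t$. It satisfies $X_0=0$ and
\[
d\rho\bigl(\del_\eps X_\eps|_{\eps=0}\bigr)>0\quad\text{on }\{\rho=1/2\}.
\]
\item $\cF_{1,\eps}$ and $\cG_{1,\eps}$ are complementary for all sufficiently small $\eps>0$.
\end{enumerate}
\end{prop}

The proof occupies this subsection and the next. We first work on $A\times B$ with $A=B=\CC$, and use the same picture in both factors.

The index $k$ runs over $\ZZ/2\ZZ$, and $j$ over $\{1,2\}$. Let $C_k$ be the circle of radius $\sqrt2$ centered at $(-1)^k$, and let $U_k$ be its closed $1/10$-neighborhood. Both annuli lie in $\{1/4<|z|<3\}$. Let $\phi_k:U_k\to S^1$ be the angle about the center of $C_k$, divided by $2\pi$. We use six slits, shown in Figure \ref{fig:slits}.
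\begin{itemize}
\item The arc $c_{k,j}$ is the chord of $C_k$ on the line $\operatorname{Im}z=(-1)^kj/4$.
\item The ray $\ell_j$ is the part of the half-line $\arg z=(-1)^j\pi/4$ which runs from $C_0$ to infinity.
\end{itemize}

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=1.3]
\draw (1,0) circle (1.414);
\draw (-1,0) circle (1.414);
\draw[very thick] (-0.392,0.25)--(2.392,0.25) node[right] {\small $c_{0,1}$};
\draw[very thick] (-0.323,0.5)--(2.323,0.5) node[right] {\small $c_{0,2}$};
\draw[very thick] (0.392,-0.25)--(-2.392,-0.25) node[left] {\small $c_{1,1}$};
\draw[very thick] (0.323,-0.5)--(-2.323,-0.5) node[left] {\small $c_{1,2}$};
\draw[very thick,->] (1.366,1.366)--(2,2) node[right] {$\ell_2$};
\draw[very thick,->] (1.366,-1.366)--(2,-2) node[right] {$\ell_1$};
\foreach \x/\y in {-0.392/0.25,2.392/0.25,-0.323/0.5,2.323/0.5,0.392/-0.25,-2.392/-0.25,0.323/-0.5,-2.323/-0.5,1.366/1.366,1.366/-1.366}
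 {\fill (\x,\y) circle (0.05);}
\node at (0.7,1.62) {$C_0$};
\node at (-1,1.62) {$C_1$};
\end{tikzpicture}
\end{center}
\caption{The two circles and the six slits}
\label{fig:slits}
\end{figure}

The slits are pairwise disjoint and miss the origin. The rays miss $U_1$. The endpoints of $c_{k,j}$ lie outside $U_{k+1}$, one on each side of $C_{k+1}$. Let $P_k$ be the set of all endpoints which lie on $C_k$.

Choose disjoint neighborhoods $N_c$ whose closures miss the origin. For an arc, we take $N_c$ bounded. For a ray, we take a thin truncated sector disjoint from $U_1$, with $x_1$ a function of $|z|$ and $x_2$ a function of $\arg z$, such that $x_1\leq-1$ for $|z|\geq3$.

Apply Lemma \ref{lemma:twist} to $U_k$, $\phi_k$ and $P_k$. We get twists $(\theta_{k,j},s_{k,j},f_{k,j})$ of $U_k$, with twist fields $T_{k,j}$, such that
\begin{equation}
\label{eqn:angle}
d\phi_k(\del_{\theta_{k,j}})>0\quad\text{on }U_k,
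\end{equation}
and such that $V_k=T_{k,1}+T_{k,2}$ has a radial zero at each point of $P_k$. If $e\in P_k$ is an endpoint of $c$, then $d\rho_c(V_k)=\rho_c+O(\rho_c^2)$ near $e$. Hence we can fix the constant $\delta$ of Subsection \ref{sec:slit} so small that, for every such $e$,
\begin{equation}
\label{eqn:disk}
D_e\subset U_k\setminus U_{k+1},
\qquad
d\rho_c(V_k)>0\quad\text{on }D_e\setminus\{e\}.
\end{equation}

Next we choose the signs of the forms $\eta_c$ and the functions $u_c$. Let $c=c_{k,j}$. By (\ref{eqn:eta}) and (\ref{eqn:disk}), the form $\eta_c$ is closed near $U_{k+1}$. Exactly one of the two disks of $c$ lies inside $C_{k+1}$, so $\int_{C_{k+1}}\eta_c=\pm1$ by Stokes' theorem. With the right sign, $\eta_c$ is cohomologous to $d\phi_{k+1}$ on $U_{k+1}$. So there is a function $u_c$ with compact support in $\CC\setminus\{0\}$ such that
\begin{equation}
\label{eqn:arc}
\eta_c+du_c=d\phi_{k+1}\quad\text{on }U_{k+1},\qquad\text{for }c=c_{k,j}.
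\end{equation}
Now let $c=\ell_j$, and put $\vartheta=(\arg z)/2\pi$. On $\{|z|\geq3\}$, the form $\eta_c$ is the pull-back by $\vartheta$ of a form on $S^1$. With the right sign, its integral is $1$. So there is a function $u_c$ which vanishes on $\{|z|\leq3\}$, depends only on $\vartheta$ on $\{|z|\geq4\}$, and satisfies
\begin{equation}
\label{eqn:ray}
\eta_c+du_c=
\begin{cases}
0&\text{on }U_1,\\
d\vartheta&\text{on }\{|z|\geq4\},
\end{cases}
\qquad\text{for }c=\ell_j.
\end{equation}

We apply Proposition \ref{prop:slit} twice, with these forms and functions.
\begin{itemize}
\item Place the four arcs in $A$, and let $c_{k,j}$ carry the field $T_{k,j}$ on $B$. This gives a function $\kappa$, forms $\Omega_{t,\eps}$, and foliations $\cG_{t,\eps}$ deforming $\cH$.
\item Exchange the roles of the factors. Place all six slits in $B$. Let $c_{k,j}$ carry the field $T_{k+1,j}$ on $A$, and let $\ell_j$ carry $T_{1,j}$. This gives a function $\kappa'$, forms $\Omega'_{t,\eps}$, and foliations $\cF_{t,\eps}$ deforming $\cV$.
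\end{itemize}
The shift of the index in the second application produces the cycle described in the introduction.

\subsection{Transversality in the plug}
\label{sec:trans}

We first check that the Reeb components of the two foliations do not meet.

\begin{lemma}
\label{lemma:disjoint}
The supports of $\kappa$ and $\kappa'$ are disjoint.
\end{lemma}

\begin{proof}
By (\ref{eqn:disk}), and since the rays end in $P_0$,
\[
\supp\kappa\subset\bigcup_k\,(U_k\setminus U_{k+1})\times U_k,
\qquad
\supp\kappa'\subset\bigcup_l\,U_{l+1}\times(U_l\setminus U_{l+1}).
\]
If $l=k$, the first factors are disjoint. If $l=k+1$, the second factors are disjoint.
\end{proof}

\begin{lemma}
\label{lemma:compact}
On any given compact subset of $\CC\times\CC$, the foliations $\cF_{1,\eps}$ and $\cG_{1,\eps}$ are complementary for all sufficiently small $\eps>0$.
\end{lemma}

\begin{proof}
For $z=(a,b)\in A\times B$, define $\Delta(z,\eps_1,\eps_2)$ by
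\[
\Omega'_{1,\eps_1}\wedge\Omega_{1,\eps_2}=\Delta(z,\eps_1,\eps_2)\,\Omega_A\wedge\Omega_B .
\]
The foliations $\cF_{1,\eps_1}$ and $\cG_{1,\eps_2}$ are complementary exactly where $\Delta\neq0$. By Lemma \ref{lemma:disjoint} and Proposition \ref{prop:slit}(a), at each point we have $\Omega'_{1,0}=\Omega_A$ or $\Omega_{1,0}=\Omega_B$. Property (b) then gives
\[
\Delta(z,0,0)=1-\kappa(z)-\kappa'(z)\geq0,
\]
with equality only if $\kappa(z)=1$ or $\kappa'(z)=1$. By Lemma \ref{lemma:positive}, it is enough to prove that $\del_{\eps_1}\Delta+\del_{\eps_2}\Delta>0$ at $(z,0,0)$ in these two cases.

\smallskip
\emph{Case 1: $\kappa(z)=1$.}
Then $a\in D_e\setminus\{e\}$ for an endpoint $e$ of an arc $c=c_{k,j}$, and $b\in U_k$. Near $z$ we have $\Omega'_{1,0}=\Omega_A$. By (b), it follows that $\Delta(z,0,\eps_2)\geq0$ for $\eps_2$ of either sign. This function vanishes at $\eps_2=0$, so $\del_{\eps_2}\Delta(z,0,0)=0$.

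For small $\eps_1$, let $L:T_bB\to T_aA$ be the slope of $\cF_{1,\eps_1}$ at $z$. Write $(\theta,s)$ for $(\theta_{k,j},s_{k,j})$. Take a basis $v_1,v_2$ of $T_aA$, and evaluate both sides of the equation defining $\Delta$ on
\[
v_1,\quad v_2,\quad\del_\theta+L\del_\theta,\quad\del_s+L\del_s .
\]
The last two vectors span the kernel of $\Omega'_{1,\eps_1}$, and $\Omega_{1,0}=J_c\,d\rho_c\wedge ds$ at $z$ by (c). The factor $J_c$ cancels, and we find
\[
\Delta(z,\eps_1,0)=\frac{\Omega'_{1,\eps_1}(v_1,v_2)}{\Omega_A(v_1,v_2)}\;d\rho_c(L\del_\theta).
\]
At $\eps_1=0$, the fraction equals $1$ and $L=0$. Hence $\del_{\eps_1}\Delta(z,0,0)=d\rho_c(\dot\cF(\del_\theta))$, where $\dot\cF$ is the variation of $(\cF_{1,\eps})$ at $z$.

We compute $\dot\cF$ by (d). Since $a\notin U_{k+1}$, only the slits in $B$ which carry $T_{k,1}$ or $T_{k,2}$ contribute. They are the arcs $c_{k+1,1}$ and $c_{k+1,2}$ and, if $k=1$, the two rays. Since $b\in U_k$, the rays contribute nothing by (\ref{eqn:ray}), and (\ref{eqn:arc}) gives $\dot\cF=d\phi_k\otimes V_k$. By (\ref{eqn:angle}) and (\ref{eqn:disk}),
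\[
\del_{\eps_1}\Delta(z,0,0)=d\phi_k(\del_{\theta_{k,j}})\cdot d\rho_c(V_k)>0 .
\]

\smallskip
\emph{Case 2: $\kappa'(z)=1$.}
Then $b\in D_e\setminus\{e\}$ for an endpoint $e\in P_k$ of a slit $c$, which may be an arc or a ray. This slit carries a field $T_{k+1,j}$, and $a\in U_{k+1}$. The first two steps of Case 1, with the factors exchanged, give
\[
\del_{\eps_1}\Delta(z,0,0)=0,
\qquad
\del_{\eps_2}\Delta(z,0,0)=d\rho_c\bigl(\dot\cG(\del_{\theta_{k+1,j}})\bigr).
\]
Since $b\notin U_{k+1}$, only the slits in $A$ which carry $T_{k,1}$ or $T_{k,2}$ contribute to $\dot\cG$. They are $c_{k,1}$ and $c_{k,2}$. Since $a\in U_{k+1}$, equation (\ref{eqn:arc}) gives $\dot\cG=d\phi_{k+1}\otimes V_k$. Therefore
\[
\del_{\eps_2}\Delta(z,0,0)=d\phi_{k+1}(\del_{\theta_{k+1,j}})\cdot d\rho_c(V_k)>0 .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plug}]
Take $R>4$ so large that $\{|z|\leq1/R\}$ misses $\overline{N_c}\cup\supp u_c$ for every slit $c$, and $\{|z|\geq R\}$ misses this set for every arc $c$. By Proposition \ref{prop:slit}(a), we have $\cF_{t,\eps}=\cV$ and $\cG_{t,\eps}=\cH$ wherever $|a|\geq R$ or $|b|\leq1/R$.

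Consider the region $\{|b|\geq R\}$. Here $\cG_{t,\eps}=\cH$ and $\kappa'=0$. By (\ref{eqn:slope}) and (\ref{eqn:gauge}), $\cF_{t,\eps}$ is the image of the foliation with slope $\eps\sum_j\eta_{\ell_j}\otimes T_{1,j}$ under the time-$\eps$ map of the horizontal field $\sum_ju_{\ell_j}T_{1,j}$. The forms $\eta_{\ell_j}$ and the functions $u_{\ell_j}$ are pulled back from the circle by $\vartheta$. So $T\cF_{t,\eps}$ is spanned by the radial direction of $B$ and a field $\del_\vartheta+X_\eps$, where $X_\eps$ is horizontal and depends only on $a$, $\vartheta$ and $\eps$. Clearly $X_0=0$, and (d) and (\ref{eqn:ray}) give
\begin{equation}
\label{eqn:X}
\del_\eps X_\eps|_{\eps=0}=V_1 .
\end{equation}
In particular, the two foliations are complementary outside $\{|a|\leq R,\ |b|\leq R\}$ for all parameters. Together with Lemma \ref{lemma:compact}, this proves (4).

Now remove the origin from $B$, and identify the rest with $S^1\times\RR$ by $b=R^{-y}\exp(2\pi i\vartheta)$. The regions $\{|b|\geq R\}$ and $\{|b|\leq1/R\}$ become $\{y\leq-1\}$ and $\{y\geq1\}$. Pick a point $e\in P_1$, and identify $A$ with $\Int D^2$ by a diffeomorphism which sends $D_e$ onto $\{\rho\leq1/2\}$. The field $V_1$ points outward along $\del D_e$ by (\ref{eqn:disk}), so (\ref{eqn:X}) gives (3). For $K$ large enough, (1) and (2) follow from Proposition \ref{prop:slit}(a) and (e).
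\end{proof}

\subsection{Insertion of the plug}
\label{sec:insert}

We recall the definition of quasi-complementary foliations from \cite[Subsection 1.1]{Me}. Fix a smooth function $\lambda$ on $[0,1]$ which vanishes to infinite order at $0$, has positive derivative on $\left]0,1\right[$, and satisfies $\lambda(r)+\lambda(1-r)=1$. For $0\leq r\leq1/2$, define a one-form on $D^2\times S^1$ by
\[
\mu_r=
\begin{cases}
\lambda(1-2\rho)\,d\vartheta+\lambda(2\rho)\,d\rho&\text{if }\rho\leq1/2,\\
\lambda(2-2\rho)\,d\rho+\lambda(2\rho-1)\bigl(d\vartheta-\lambda(1-2r)\,d\psi\bigr)&\text{if }\rho\geq1/2.
\end{cases}
\]
For $1/2\leq r\leq1$, put $\mu_r=\lambda(2-2r)\mu_{1/2}+\lambda(2r-1)\,d\vartheta$.

Let $p,q\geq2$, and let $\Sigma$ be a closed manifold of dimension $p-2$. The \emph{multifold Reeb component} with core $\Sigma$ is the manifold
\[
C_\Sigma=\Sigma\times D^2\times D^{q-1}\times S^1,
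\]
with points $(\sigma,a,x,\vartheta)$, equipped with two foliations. The foliation $\cF_\Sigma$ has dimension $q$, and its leaves are the fibers of $(\sigma,a)$. The foliation $\cG_\Sigma$ has dimension $p$, and it is tangent to $\ker dx\cap\ker\mu_r$, where $r=|x|$.

\begin{dfn}
Let $\cF$ and $\cG$ be foliations of dimensions $q$ and $p$ on a manifold $M$ of dimension $p+q$. We say that $\cG$ is \emph{quasi-complementary} to $\cF$ if they are transverse outside finitely many disjoint embedded components $C_\Sigma\subset M$, and $(\cF,\cG)=(\cF_\Sigma,\cG_\Sigma)$ on each of these.
\end{dfn}

\begin{thm}
\label{thm:resolve}
Let $p,q\geq2$, and let $\cG$ be quasi-complementary to $\cF$. Then there are smooth paths of foliations from $\cF$ to a foliation $\cF'$ and from $\cG$ to a foliation $\cG'$, such that $\cF'$ and $\cG'$ are complementary. Moreover, $\cF'$ is concordant to $\cF$ and $\cG'$ is concordant to $\cG$. The paths and the concordances are supported in the interiors of the multifold Reeb components.
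\end{thm}

\begin{proof}
It is enough to treat one component $C_\Sigma$. The formulas for $\mu_r$ show the following.
\begin{enumerate}
\item[(R1)] $\mu_r(\del_\vartheta)\geq0$. Equality holds only where $\rho=1/2$ and $r\leq1/2$, and there $\mu_r=d\rho$.
\end{enumerate}
For $r>1/2$, we have $\mu_r=\alpha\,d\vartheta+\beta\,d\rho$. Here $\alpha>0$ and $\beta$ are functions of $(r,\rho)$, and $\beta$ vanishes to infinite order at $\rho=0$. Take a function $\chi(r)$ equal to $0$ for $r\leq5/8$ and to $1$ for $r\geq3/4$, and replace the coordinate $\vartheta$ by
\[
\vartheta+\chi(r)\int_0^\rho\frac{\beta(r,\rho')}{\alpha(r,\rho')}\,d\rho' .
\]
This is a smooth change of coordinates on $C_\Sigma$, and it does not affect the description of $\cF_\Sigma$. On a level set of $x$ with $r>1/2$, the form $\mu_r$ now reads $\alpha\,d\vartheta+(1-\chi)\beta\,d\rho$. So (R1) still holds, and we also have:
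\begin{enumerate}
\item[(R2)] On $\{r\geq3/4\}$, the leaves of $\cG_\Sigma$ are the fibers of $(x,\vartheta)$.
\end{enumerate}

Let $h(x)$ be the affine function of $|x|^2$ which equals $-2$ at $r=3/4$ and $2$ at $r=1$. On the part of $C_\Sigma$ where $\rho<1$, define
\[
H(\sigma,a,x,\vartheta)=(\sigma,a,\vartheta,h(x))\in\Sigma\times\Int D^2\times S^1\times\RR .
\]
Take $\cF_{t,\eps}$, $\cG_{t,\eps}$ and $K$ from Proposition \ref{prop:plug}. Let $\widehat\cF_{t,\eps}$ be the foliation of codimension $p$ on the target of $H$ which is a copy of $\cF_{t,\eps}$ on each level set of $\sigma$. The map $H$ is a submersion where $x\neq0$. At $x=0$ we have $h<-1$, so $H$ is transverse to $\widehat\cF_{t,\eps}$ there as well, by Proposition \ref{prop:plug}(3). Hence
\[
\cF'_{t,\eps}=H^*\widehat\cF_{t,\eps}
\]
is a foliation of dimension $q$. It agrees with $\cF$ where $a\notin K$ or $h>1$, and we extend it to $M$ by $\cF$.

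Using $x/r$ and $y=h(x)$ as coordinates, identify the shell $\{r\geq3/4,\ \rho<1\}$ with
\[
\Sigma\times S^{q-2}\times\bigl(\Int D^2\times S^1\times[-2,2]\bigr).
\]
On the shell, define $\cG'_{t,\eps}$ by $T\cG'_{t,\eps}=T\Sigma\oplus T\cG_{t,\eps}$. By (R2) and Proposition \ref{prop:plug}(2), it agrees with $\cG$ where $a\notin K$ or $|y|>1$. We extend it to $M$ by $\cG$.

We claim that $\cF'_{1,\eps}$ and $\cG'_{1,\eps}$ are complementary on $C_\Sigma$ for small $\eps>0$. On the shell we have $T\cF'_{1,\eps}=TS^{q-2}\oplus T\cF_{1,\eps}$, so this follows from Proposition \ref{prop:plug}(4). Near $\{\rho=1\}$ nothing has changed, and the foliations are complementary by (R1). On the compact set $\{r\leq3/4\}$ we have $\cG'_{1,\eps}=\cG_\Sigma$. There, $T\cF'_{1,\eps}$ is spanned by $\del_{x_1},\dots,\del_{x_{q-1}}$ and $\del_\vartheta+X_\eps$, where $X_\eps=0$ for $a\notin K$. So the two foliations are complementary exactly where
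\[
\Delta=\mu_r(\del_\vartheta+X_\eps)
\]
is non-zero. By (R1), $\Delta\geq0$ for $\eps=0$. At a zero, we have $\rho=1/2$ and $\mu_r=d\rho$, so $\del_\eps\Delta>0$ by Proposition \ref{prop:plug}(3). Lemma \ref{lemma:positive} proves the claim.

Fix such an $\eps$, and put $\cF'=\cF'_{1,\eps}$ and $\cG'=\cG'_{1,\eps}$. We have $\cF'_{0,0}=\cF$ and $\cG'_{0,0}=\cG$. A path in $\Pi$ from $(0,0)$ to $(1,\eps)$ which pauses at the corner gives the smooth paths of foliations.

The concordance in Proposition \ref{prop:plug}(2), multiplied by $\Sigma$ and by the points of $S^{q-2}$, joins $\cG'$ to $\cG$. For $\cF'$, replace $h$ by $(1-\tau)h+2\tau$ in the definition of $H$, for $\tau\in[0,1]$, and pull back $\widehat\cF_{1,\eps}$ by this homotopy. By Proposition \ref{prop:plug}(1), the pull-back is defined by the submersion $(\sigma,a)$ wherever $a\notin K$, $h>1$ or $\tau=1$. So it is a concordance from $\cF'$ to $\cF$ with the required support.
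\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:deform}}
\label{sec:proof}

We use two known results. The second is the case of \cite[Theorem A]{Me} in which the boundary is empty.

\begin{thm}[Thurston \cite{Th1,Th3}]
\label{thm:Thurston}
Let $\xi$ be a plane field on a closed manifold $M$. If $\xi$ has codimension one, or if $TM/\xi$ is of Haefliger type, then $\xi$ is homotopic to the tangent plane field of a foliation.
\end{thm}

\begin{thm}[Meigniez \cite{Me}]
\label{thm:Meigniez}
Let $\cF$ be a foliation of dimension $q\geq2$ and codimension $p\geq2$ on a closed manifold, and let $\gamma$ be a Haefliger structure with normal bundle $T\cF$. Then $\gamma$ is concordant to a foliation which is quasi-complementary to $\cF$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:deform}]
Take the foliation $\cG$ given by Theorem \ref{thm:Meigniez}, and apply Theorem \ref{thm:resolve} to $(\cF,\cG)$.
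\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (1) implies (2). If $\xi^1$ is homotopic to a foliation, then $\xi^2\cong TM/\xi^1$ is isomorphic to the normal bundle of this foliation. The same holds with the indices exchanged, so (2) implies (3).

Assume (3). It is enough to find complementary foliations $\cF'$ and $\cG'$ such that $T\cF'$ is homotopic to $\xi^1$. Indeed, the complements of a fixed plane field form an affine space. So we can move $\xi^2$ to the orthogonal complement of $\xi^1$ for some metric, carry the orthogonal complement along the homotopy of $\xi^1$, and finally move it to $T\cG'$.

If one of the ranks is one, we may assume that $\xi^1$ has codimension one. Theorem \ref{thm:Thurston} makes it integrable, and any complementary line field is integrable. Suppose that both ranks are at least two. Since $\xi^2$ is of Haefliger type, $\xi^1$ is homotopic to $T\cF$ for a foliation $\cF$. Since $T\cF\cong\xi^1$ is of Haefliger type, Theorem \ref{thm:deform} applies to $\cF$. It gives complementary foliations $\cF'$ and $\cG'$ with $T\cF'$ homotopic to $T\cF$.
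\end{proof}

\section{Para-complex structures and spheres}
\label{chap:para}

It remains to verify condition (3) of Theorem \ref{thm:main} in examples. Trivial bundles are of Haefliger type, and so is any pull-back of a bundle of Haefliger type. We also use Thurston's theorem \cite{Th2} that the homotopy fiber of $B\Gamma_q\to BO(q)$ is $(q+1)$-connected. By obstruction theory, it has the following consequence.

\begin{thm}[Thurston \cite{Th2}]
\label{thm:connected}
Every vector bundle of rank $q$ over a CW complex of dimension at most $q+2$ is of Haefliger type.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:four}]
If one of the ranks is one, condition (2) of Theorem \ref{thm:main} holds by Theorem \ref{thm:Thurston}. Theorem \ref{thm:connected} covers bundles of rank two on a four-manifold and bundles of rank three on a five-manifold. An orientable bundle of rank two on a five-manifold is pulled back from $\CC P^2$, the five-skeleton of $\CC P^\infty$. So it is of Haefliger type as well.
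\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simply}]
By Corollary \ref{cor:four}, such a pair exists if and only if the manifold has a two-plane field. Any such field is orientable. For a given metric, an oriented two-plane field is the same as a pair of unit sections of $\Lambda^+$ and $\Lambda^-$. So it exists if and only if there is an almost complex structure for each of the two orientations. A closed simply connected oriented four-manifold is almost complex if and only if $b_2^+$ is odd; see \cite[Section 1.4]{GS}. Reversing the orientation exchanges $b_2^+$ and $b_2^-$.
\end{proof}

For spheres, we need one more source of Haefliger structures.

\begin{lemma}
\label{lemma:stable}
A stably trivial vector bundle $\xi$ of rank $q$ over a finite CW complex $X$ of dimension at most $2q$ is of Haefliger type.
\end{lemma}

\begin{proof}
For large $N$, the bundle $\xi$ is pulled back by a map $X\to O(N)/O(q)$ from the rank-$q$ bundle $\nu$ associated with $O(N)\to O(N)/O(q)$. Reflections define a map $\RR P^{N-1}\to O(N)$. It induces an embedding of $Q=\RR P^{N-1}/\RR P^{q-1}$ in $O(N)/O(q)$, and the image contains the $2q$-skeleton of the standard cell structure; see \cite[Section 3.D]{Hat}. Thus $\xi$ is a pull-back of $\nu|_Q$.

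The pull-back of $\nu|_Q$ to $\RR P^{N-1}$ is trivial, because the map $\RR P^{N-1}\to O(N)/O(q)$ lifts to $O(N)$. By the cofiber sequence
\[
\RR P^{N-1}\to Q\to S(\RR P^{q-1}),
\]
the bundle $\nu|_Q$ is pulled back from the suspension $S(\RR P^{q-1})$. This complex has dimension $q$, so Theorem \ref{thm:connected} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The condition is clearly necessary. Conversely, suppose that $S^n$ has a $k$-plane field. Passing to a complement if necessary, we may assume that $2k\leq n$. Then $S^n$ has $k$ independent vector fields \cite[Section 27]{St}. They span a trivial bundle $\xi^1$. A complement $\xi^2$ is stably trivial, and its rank $n-k$ is at least $n/2$. By Lemma \ref{lemma:stable} and Theorem \ref{thm:main}, the splitting $(\xi^1,\xi^2)$ is homotopic to an integrable one.
\end{proof}

\end{document}
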